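# Probabilistic and Quantum Time Can Collapse to Linear Time Relative to an Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oracle relative to which
$$\mathsf P=\mathsf{BPP}=\mathsf{BQP}=\mathsf{NP}\cap\mathsf{coNP}=\mathsf{ZPTIME}(n).$$
In particular, $\mathsf{BPP}=\mathsf{BPTIME}(n)$ relative to this oracle. Fortnow and Sipser announced such a collapse in 1989 and retracted it in 1997. We also determine exactly which separations from probabilistic linear time relativize. For nondecreasing time-constructible $t(n)\ge n^2$, the separation $\mathsf{BPTIME}(n)\ne\mathsf{BPTIME}(t)$ holds relative to every oracle if and only if some iterate of $t$ exceeds $2^n$ infinitely often.

## 1. Introduction

Antonelli, Dal Lago, Davoli, Oitavem and Pistone [1] characterize the polynomial-time random functions in bounded arithmetic. Their motivating question, made explicit in [2], is whether bounded-error computation can be treated syntactically, by enumerating algorithms that are certified to have bounded error. The most basic consequence of an efficient enumeration would be a time hierarchy theorem. Yet it is unknown whether $\mathsf{BPTIME}(n)\neq\mathsf{BPP}$. We settle the relativized form of this problem.

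### Previous results

- Karpinski and Verbeek [15] separated probabilistic time classes by padding and exhaustive search. Their method separates $\mathsf{BPTIME}(n)$ from $\mathsf{BPTIME}(t)$ when a constant number of compositions of $t$ reaches exponential growth. For smaller $t$ the problem is open; see [18].
- Tighter hierarchies are known with advice [5, 9, 19] and for promise problems [13].
- There is an oracle that speeds up *deterministic* exponential time to Las Vegas linear time [16]. This does not collapse probabilistic time, because probabilistic machines can themselves use the speed-up.
- Fortnow and Sipser [10] announced an oracle with $\mathsf{BPP}=\mathsf{BPTIME}(n)$, and later retracted the result [11].
- Rettinger and Verbeek [21] proved the collapse, with almost exponential gaps, for *truth-table* oracle access. I know of no published proof for ordinary adaptive access.

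### New results

Oracle access is unrestricted throughout. Time classes allow constant factors. A $\mathsf{ZPTIME}$ algorithm always halts within its time bound, never errs, and answers "?" with probability at most $1/2$. Quantum machines may be taken in any standard countable model that includes probabilistic machines. Logarithms are binary.

A *time bound* is a nondecreasing time-constructible function $t$ with $t(n)\ge n^2$. Write $t_k$ for its $k$-fold iterate. Call $t$ *tame* if, for every $k$, we have $t_k(n)\le 2^n$ for all sufficiently large $n$. Polynomial and quasipolynomial time bounds are tame.

**Theorem 1.** *For every tame time bound $t$ there is an oracle $A$ such that*
$$\mathsf{ZPTIME}^A(n)=\bigcup_k\mathsf{DTIME}^A(t_k)=\bigcup_k\mathsf{BPTIME}^A(t_k)=\bigcup_k\mathsf{BQTIME}^A(t_k).$$
*This class also contains every language $L$ such that both $L$ and its complement have classical or quantum interactive proofs with an $A$-oracle verifier running in time $O(t_k)$, for some $k$.*

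Taking $t(n)=n^2$ gives an oracle relative to which
$$\mathsf{ZPTIME}(n)=\mathsf P=\mathsf{BPP}=\mathsf{BQP}=\mathsf{NP}\cap\mathsf{coNP}=\mathsf{QMA}\cap\mathsf{coQMA}=\mathsf{IP}\cap\mathsf{coIP}.$$
Thus no relativizing argument separates linear from polynomial time for zero-error, one-sided-error, two-sided-error or quantum computation. This remains so if the argument may assume $\mathsf P=\mathsf{BPP}$. (Barak's hierarchy from complete problems [5] needs a stronger notion of completeness, with one polynomial overhead for all reductions.)

The range of $t$ in Theorem 1 is optimal.

**Theorem 2.** *Let $t$ be a time bound. Then $\mathsf{BPTIME}^A(n)\neq\mathsf{BPTIME}^A(t)$ for every oracle $A$ if and only if $t$ is not tame.*

The "if" direction is the Karpinski–Verbeek argument. The new direction says that no relativizing argument can extend its range. Section 5 also shows that the linear number of coins in our simulation cannot be reduced to $n^{1-\varepsilon}$. Section 6 returns to the certification question of [1, 2].

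### The idea

As usual for semantic classes [8, 10, 12], we handle each machine in one of two ways. Either we make it violate its promise, or we write its answers into the oracle, where they can be found by sampling.

The second option is circular. A machine can read its own encoded answers. It can also read the encoded answers of other machines on longer inputs, and these depend on its own answers.

We break the circle by leaving a few oracle cells blank. Which cells must be blank depends on the lower part of the oracle, and we have no bound on the query complexity of this dependence. However, a bound on *block sensitivity* concerns only a small family of oracles at a time. For such a family we can blank, in every member, all cells that any member requires. The union is still sparse, and the blanks no longer distinguish the members. This lets us carry a sensitivity bound through the construction.

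## 2. Stability

We consider assignments of values to coordinates, where every coordinate has a length. For an oracle, the coordinates are binary strings.

A list of assignments $Y^0,Y^1,\dots,Y^b$ has *load at most $w$ up to length $h$* if, for each coordinate $u$ of length at most $h$, at most $w$ indices $i$ satisfy $Y^i(u)\ne Y^0(u)$. Repetitions in the list are allowed, and so is $w=0$.

**Definition.** A Boolean function $G$ on a set of assignments is *$(h,K,B)$-stable* if the following holds. Whenever $b\le B$ and $Y^0,\dots,Y^b$ lie in its domain and have load at most $w$ up to length $h$,
$$|\{i:G(Y^i)\ne G(Y^0)\}|\le Kw.$$

This is a version of fractional block sensitivity [3, 22] for families of bounded size. Stability is preserved by increasing $h$ or $K$, decreasing $B$, or shrinking the domain.

A *test* is a family $f=(f_x)_{x\in\{0,1\}^*}$ of partial functions from oracles to $\{0,1\}$. It is *total at $A$* if every $f_x(A)$ is defined. In that case its language is $\{x:f_x(A)=1\}$. A test is *$q$-stable* if, whenever $n\ge2$ and $|x|\le n$:

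1. Both the definedness and the value of $f_x(A)$ depend only on strings of length at most $q(n)$.
2. The function $f_x$ is $(q(n),q(n),\infty)$-stable on its domain.

A pair $(W_0,W_1)$ of clocked oracle verifiers defines a test. Put $f_x(A)=v$ if some prover makes $W_v^A(x)$ accept with probability at least $2/3$, and no prover makes $W_{1-v}^A(x)$ accept with probability above $1/3$. A prover is an arbitrary strategy. It may be chosen depending on $x$ and $A$, so it needs no oracle queries.

A bounded-error algorithm is the special case in which the prover is ignored and $W_0$ negates $W_1$. So every language mentioned in Theorem 1 is the language of such a test.

**Lemma 3.** *If the verifiers have clock $O(t_k)$, their test is $t_{k'}$-stable for some $k'\geq1$.*

*Proof.* We use the hybrid argument of [7]. Let $T=c\,t_k(n)+c$ bound the number and length of queries on inputs of length at most $n$. Suppose that $f_x$ is defined on $A^0,\dots,A^b$, and that this list has load at most $w$ up to length $T$.

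Let $v=f_x(A^0)$. Fix a prover that makes $W_v^{A^0}(x)$ accept with probability at least $2/3$. After purification, the whole interaction is a quantum algorithm with at most $T$ queries. Let $\mu_\tau(z)$ be the squared amplitude on query string $z$ at the $\tau$-th query under $A^0$. Put
$$\Delta_i=A^i\triangle A^0,\qquad Q_i=\sum_\tau\mu_\tau(\Delta_i).$$
The load assumption gives $\sum_iQ_i\le wT$.

Replace the queries one at a time. The final states under $A^0$ and $A^i$ are then seen to be at distance at most
$$2\sum_\tau\sqrt{\mu_\tau(\Delta_i)}\le2\sqrt{TQ_i}.$$
The acceptance probabilities therefore differ by at most $4\sqrt{TQ_i}$.

If $f_x(A^i)\ne v$, the fixed prover is accepted under $A^i$ with probability at most $1/3$. Hence $Q_i\ge1/(144T)$, and there are at most $144T^2w$ such indices. Finally, $t_{k+i}(n)\ge t_k(n)^{2^i}$, so some iterate of $t$ is at least $144T^2$ for all $n\ge2$. ∎

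## 3. A blanking lemma

The symbol $\bot$ means *blank*. The next lemma adapts Nisan's certificate argument [20], and its iteration in [6], to certain partial functions.

**Lemma 4.** *Let $U$ be finite, $\Omega\subseteq\{0,1,\bot\}^U$, $\alpha^*\in\Omega$ and $G:\Omega\to\{0,1\}$. Let $D\ge1$ be an integer. Assume:*

1. *$\Omega$ is closed under resetting any coordinate to its value in $\alpha^*$.*
2. *There are no $\beta^0,\dots,\beta^{D+1}\in\Omega$ such that $G(\beta^i)\ne G(\beta^0)$ for all $i\ge1$ and the sets $\{u:\beta^i(u)\ne\beta^0(u)\}$, $i\geq1$, are pairwise disjoint.*

*Then there is $C\subseteq U$ with $|C|\le3D^3$ such that $G$ takes at most one value on*
$$\Omega_C=\{\alpha\in\Omega:\alpha\text{ is blank on }C\}.$$

*Proof.* If $\Omega_C$ is nonempty, then by assumption 1 it contains the point $\alpha_C$ that is blank on $C$ and equals $\alpha^*$ elsewhere.

*Claim.* For such a $C$ there is $H\subseteq U\setminus C$ with $|H|\le D^2$ such that every $\beta\in\Omega_C$ agreeing with $\alpha^*$ on $H$ satisfies $G(\beta)=G(\alpha_C)$.

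The *support* of $\beta\in\Omega_C$ is the set where it differs from $\alpha_C$. Call $\beta$ *minimal* if $G(\beta)\neq G(\alpha_C)$ and resetting any one coordinate of its support changes $G$. The support of a minimal point is nonempty, and by assumption 2 it has size at most $D$.

Choose a maximal family of minimal points with pairwise disjoint supports. By assumption 2 it has at most $D$ members. Let $H$ be the union of their supports. If some $\beta$ violated the claim, we could reset coordinates of its support, preserving $G$, until we reached a minimal point. Its support would avoid $H$, contradicting maximality. This proves the claim.

Put $C_0=\emptyset$. For $i=0,\dots,2D$, apply the claim to $C_i$ to obtain $H_i$, and put
$$v_i=G(\alpha_{C_i}),\qquad C_{i+1}=C_i\cup H_i.$$
If some $\Omega_{C_i}$ is empty, stop and take $C=C_i$. Otherwise take $C=C_{2D+1}$. In both cases $|C|\le(2D+1)D^2\le3D^3$.

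In the second case, let $\alpha\in\Omega_C$, and obtain $\beta_i$ from $\alpha$ by resetting $H_i$. Then $\beta_i\in\Omega_{C_i}$, so $G(\beta_i)=v_i$. The sets $H_i$ are pairwise disjoint, so at most $D$ of the bits $v_i$ differ from $G(\alpha)$. Hence $G(\alpha)$ is the majority of $v_0,\dots,v_{2D}$, which does not depend on $\alpha$. ∎

## 4. The oracle

Fix a tame $t$. List as $f^1,f^2,\dots$ the tests of all pairs of verifiers clocked by $O(t_k)$, for all $k$. By Lemma 3, $f^j$ is $q_j$-stable for some iterate $q_j$ of $t$. This is the only property of the tests that we use.

### 4.1 Parameters

For $n\ge2$, define
$$h_0(n)=n,\qquad h_j(n)=h_{j-1}(q_j(n)),$$
$$D_0(n)=1,\qquad D_j(n)=q_j(n)\cdot D_{j-1}(q_j(n))^{\lfloor\log q_j(n)\rfloor}.$$
Both families are nondecreasing in $j$ and $n$. For $j\geq1$, the function $h_j$ is an iterate of $t$ and $h_j\ge q_j$. Induction on $j$ gives
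$$\log D_j(n)\le j(\log h_j(n))^j.$$

Fix $k$ and $i$, and put $a=\lceil n^{1/2^i}\rceil$. Since $t_i(a)\ge n$, tameness gives $t_k(n)\le t_{k+i}(a)\le2^a$ for large $n$. Thus $\log t_k(n)=n^{o(1)}$ for every $k$. Consequently, for every $j$,
$$3D_j(n)^3\le2^n\quad\text{for all sufficiently large }n.\tag{1}$$

### 4.2 Cells and levels

For $m\ge1$, put $n_m=2^m$. The *level* of an input $x$ is the least $m\geq1$ with $|x|\le n_m$. Let $X_m$ be the set of inputs of level $m$. Let $\hat x$ be $x$ with every bit doubled, followed by $01$.

For every $x\in X_m$ and every *track* $p\in\{1,\dots,m\}$, the pair $(p,x)$ owns the following *cells of level $m$*:

- a *sample cell* with address $0\,1^p\,0\,\hat x\,r$, for each $r\in\{0,1\}^{6n_m}$;
- one *direct cell* with address $1\,1^p\,0\,\hat x\,0^{h_p(n_m)}$.

Addresses are distinct. The length of a cell is the length of its address. Every cell of level $m$ has length greater than $n_m$. A direct cell of level $m$ on track $p$ has length greater than $h_p(n_m)$.

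A cell holds $0$, $1$ or $\bot$. We identify an assignment to all cells with the oracle
$$\{av:\text{the cell with address }a\text{ holds }v\in\{0,1\}\}.$$

A *layer* is an assignment to the finitely many cells of one level. An *$m$-prefix* is an assignment to all levels strictly below $m$. If $\sigma$ is an $m$-prefix and $\alpha$ is a layer of level $m$, then $\sigma\alpha$ is an $(m+1)$-prefix.

### 4.3 Conditions

A *$j$-condition* consists of an integer $s\ge\max(j,1)$, an $s$-prefix called the *stem*, and rules that recursively generate the *legal* $m$-prefixes for $m\geq s$.

The stem is the only legal $s$-prefix. To each legal $m$-prefix $\sigma$, the rules assign:

- a set $R(\sigma)$ of sample cells of level $m$;
- a bit $V_{p,x}(\sigma)$ for each $p\le j$ and $x\in X_m$.

The prefix $\sigma\alpha$ is legal exactly when $\sigma$ is legal and the following hold.

- **(L1)** The layer $\alpha$ is blank on $R(\sigma)$.
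- **(L2)** For $p\le j$ and $x\in X_m$, the direct cell of $(p,x)$ holds $V_{p,x}(\sigma)$, and each of its sample cells holds $V_{p,x}(\sigma)$ or $\bot$.
- **(L3)** In total, at most $2^{5n_m}$ cells on tracks $p\le j$ are blank in $\alpha$.

Tracks above $j$ are constrained only by (L1). As part of the definition, we require two invariants for every $m\ge s$.

- **(I1)** $|R(\sigma)|\le j\,2^{2n_m+1}$ for every legal $m$-prefix $\sigma$.
- **(I2)** For $p\le j$ and $x\in X_m$, the function $V_{p,x}$ is $(h_j(n_m),D_j(n_m),2^{n_m})$-stable on the legal $m$-prefixes.

Nothing is required about how $R(\sigma)$ depends on $\sigma$. Since $j\le m$, (I1) implies $|R(\sigma)|\le2^{3n_m}$.

Let $\sigma$ be a legal $m$-prefix. Let $F\supseteq R(\sigma)$ be a set of at most $2^{5n_m}$ sample cells of level $m$. Define the layer $\operatorname{fill}(\sigma,F)$ to be blank on $F$ and on all tracks above $j$, and to hold $V_{p,x}(\sigma)$ in every remaining cell of $(p,x)$. This layer satisfies (L1)–(L3).

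An oracle is *legal* if its $m$-prefix is legal for every $m\ge s$. By repeated filling, every legal prefix extends to a legal oracle.

A condition *refines* another if each of its legal prefixes is legal for the other. We start from the $0$-condition with $s=1$, empty stem and $R\equiv\emptyset$.

### 4.4 Fixing an answer in advance

The next lemma is the main step. For a test that cannot be made to violate its promise, a few extra blanks make the answer on $x$ a stable function of the levels below that of $x$.

**Lemma 5.** *Fix a $(j-1)$-condition whose stem is an $s$-prefix. Suppose that $f^j$ is total at every legal oracle. Let $x\in X_\ell$ with $\ell\ge s$, and put*
$$n=n_\ell,\qquad h=h_j(n),\qquad D=D_j(n).$$
*Assume $3D^3\le2^n$. Then one can assign to every legal $m$-prefix $\sigma$, $m\ge\ell$, a bit $g_x(\sigma)$ and a set $C_x(\sigma)$ of at most $2^n$ sample cells of level $m$, so that:*

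**(a)** *For every $m\ge\ell$, the function $g_x$ is $(h,D,2^n)$-stable on the legal $m$-prefixes.*

**(b)** *Let $A$ be a legal oracle with $m$-prefixes $\sigma_m$. If $A$ is blank on $C_x(\sigma_m)$ for every $m\ge\ell$, then $f^j_x(A)=g_x(\sigma_\ell)$.*

*Proof.* We drop the subscript $x$ from $g$ and $C$. Put
$$q=q_j(n),\qquad\lambda=\lfloor\log q\rfloor,\qquad E=D_{j-1}(q),\qquad K_m=qE^{\max(0,\lambda+1-m)}.$$
Then $\lambda\geq\ell$, $h=h_{j-1}(q)\ge q$, and $K_m\le D$ for all $m\ge1$. We define $g$ and $C$ by downward induction on $m$, maintaining two statements:

**(A$_m$)** The function $g$ is $(h,K_m,2^n)$-stable on the legal $m$-prefixes.

**(B$_m$)** If $\sigma$ is a legal $m$-prefix, $\sigma\alpha$ is legal, and $\alpha$ is blank on $C(\sigma)$, then $g(\sigma\alpha)=g(\sigma)$.

**Base: all $m>\lambda$.** Here $n_m>q$, so an $m$-prefix determines the oracle on all strings of length at most $q$. Let $g(\sigma)$ be the common value of $f^j_x$ on the legal oracles extending $\sigma$. Put $C(\sigma)=\emptyset$. Then (B$_m$) is immediate. To obtain (A$_m$), extend the given prefixes to legal oracles and apply the $q_j$-stability of $f^j$.

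**Step: defining $g$ and $C$.** Let $\ell\le m\le\lambda$, and assume (A$_{m+1}$). Fix a legal $m$-prefix $\sigma$. Consider $g(\sigma\alpha)$ as a function of the layers $\alpha$ for which $\sigma\alpha$ is legal.

This function depends only on the sample cells. Indeed, the direct cells on tracks below $j$ are determined by $\sigma$. The direct cells on a track $p\ge j$ have length greater than $h_p(n_m)\ge h$. By (A$_{m+1}$) with $b=1$ and $w=0$, changing them does not affect $g$.

Let $\Omega$ be the set of restrictions of these layers to the sample cells, and let $G$ be the induced function on $\Omega$. Let $\alpha^*$ be the restriction of $\operatorname{fill}(\sigma,R(\sigma))$. We check the two assumptions of Lemma 4.

1. Resetting a cell to its value in $\alpha^*$ preserves (L1) and (L2). It creates no new blank on a track below $j$, so it also preserves (L3).
2. Pairwise disjoint changes have load at most $1$ up to length $h$. Since $D+1\le2^n$ and $K_{m+1}\le D$, assumption 2 follows from (A$_{m+1}$).

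Lemma 4 gives a set $C(\sigma)$ of size at most $3D^3\le2^n$ such that $G$ takes at most one value on $\Omega_{C(\sigma)}$. This set is nonempty, as witnessed by $\operatorname{fill}(\sigma,R(\sigma)\cup C(\sigma))$. Define $g(\sigma)$ to be that value. Then (B$_m$) holds.

**Step: proving stability.** Let $\sigma^0,\dots,\sigma^b$ be legal $m$-prefixes, with $b\le2^n$ and load at most $w$ up to length $h$. Take the union of all the blanks they require:
$$F=\bigcup_{i=0}^b\bigl(R(\sigma^i)\cup C(\sigma^i)\bigr).$$
Since $2\le n\le n_m$,
$$|F|\le(2^n+1)(2^{3n_m}+2^n)\le2^{4n_m+2}\le2^{5n_m}.$$
Therefore each $\tau^i=\sigma^i\operatorname{fill}(\sigma^i,F)$ is legal. By (B$_m$), we have $g(\tau^i)=g(\sigma^i)$.

The new layers all have the same blank cells. So a level-$m$ cell owned by $(p,y)$ can differ between $\tau^i$ and $\tau^0$ only if
$$p<j\quad\text{and}\quad V_{p,y}(\sigma^i)\ne V_{p,y}(\sigma^0).$$
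Because $n\le n_m\le q$, invariant (I2) of the $(j-1)$-condition shows that $V_{p,y}$ is $(h,E,2^n)$-stable. Thus each cell of level $m$ differs for at most $Ew$ indices $i$. Each lower cell of length at most $h$ differs for at most $w\le Ew$ indices.

The list $\tau^0,\dots,\tau^b$ therefore has load at most $Ew$ up to length $h$. By (A$_{m+1}$),
$$|\{i:g(\sigma^i)\ne g(\sigma^0)\}|=|\{i:g(\tau^i)\ne g(\tau^0)\}|\le K_{m+1}Ew=K_mw.$$
This proves (A$_m$) and completes the induction.

Part (a) follows from $K_m\le D$. For part (b), the statements (B$_m$) give
$$g(\sigma_\ell)=g(\sigma_{\ell+1})=\dots=g(\sigma_{\lambda+1})=f^j_x(A).\qquad∎$$

### 4.5 One stage

**Lemma 6.** *Every $(j-1)$-condition is refined by a $j$-condition with one of the following properties:*

1. *The test $f^j$ is total at no legal oracle.*
2. *The test $f^j$ is total at every legal oracle $A$. Moreover, for all sufficiently large $m$ and all $x\in X_m$, we have $f^j_x(A)=V_{j,x}(\sigma_m)$, where $\sigma_m$ is the $m$-prefix of $A$.*

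*Proof.* Let the old stem be an $s$-prefix. In both cases below, the new stem is legal for the old condition. We keep the rules $V_{p,x}$ for $p<j$, and we only enlarge $R$. The new requirements (L1)–(L3) thus imply the old ones. By induction on $m$, every new legal prefix is an old legal prefix. Hence the rules below are well defined and give a refinement. Invariant (I2) for $p<j$ is inherited by monotonicity.

*Case 1: $f^j_x(A)$ is undefined for some $x$ and some old legal oracle $A$.* Choose $s'\ge\max(s,j)$ with $2^{s'}>q_j(\max(2,|x|))$. Take the $s'$-prefix of $A$ as the new stem. Keep $R$, and let every $V_{j,y}$ be constantly $0$. Both invariants hold. The stem forces $f^j_x$ to be undefined, so property 1 holds.

*Case 2: $f^j$ is total at every old legal oracle.* By (1), choose $s'\ge\max(s,j)$ such that $3D_j(n)^3\le2^n$ for all $n\ge2^{s'}$. Take any old legal $s'$-prefix as the new stem.

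Apply Lemma 5, in the old condition, to every $x$ of level at least $s'$. For an old legal $m$-prefix $\sigma$ with $m\geq s'$, set
$$V_{j,x}(\sigma)=g_x(\sigma)\quad(x\in X_m),\qquad
R'(\sigma)=R(\sigma)\cup\bigcup_{\ell=s'}^{m}\ \bigcup_{x\in X_\ell}C_x(\sigma).$$
The union involves fewer than $2^{n_m+1}$ inputs, each contributing at most $2^{n_m}$ cells. This gives (I1). Lemma 5(a) gives (I2) for $p=j$. Every new legal oracle is an old legal oracle and has all the blanks required in Lemma 5(b). So property 2 holds for all $m\geq s'$. ∎

### 4.6 Proof of Theorem 1

Apply Lemma 6 successively for $j=1,2,\dots$. Each stem extends the previous one, and the $j$-th stem assigns all levels below $j$. The union of the stems is therefore an oracle $A$. It is legal for every condition in the sequence, because all later stems are legal for that condition.

Let $L$ belong to one of the classes in Theorem 1, or have interactive proofs as described there. Then $L$ is the language of some test $f^j$ that is total at $A$. So property 2 of Lemma 6 holds at stage $j$. For all but finitely many $x$, the bit prescribed for the cells of $(j,x)$ is $L(x)$. Store the exceptions in a finite table. For any other $x$, let $m$ be its level. We may assume $|x|\ge2$, so $|x|\le n_m\le2|x|$.

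*Zero-error linear time.* Choose $r\in\{0,1\}^{6n_m}$ uniformly. Read the corresponding sample cell of $(j,x)$ using two oracle queries. Output its bit, or "?" if it is blank. Since $j$ is a constant, this takes time $O(|x|)$. By (L2) the algorithm never errs. By (L3) it outputs "?" with probability at most $2^{-n_m}$. Hence $L\in\mathsf{ZPTIME}^A(n)$.

*Deterministic time.* Read the direct cell of $(j,x)$, which holds $L(x)$ by (L2). This takes time $O(h_j(2|x|))$. Since $h_j(2|x|)\le h_j(t(|x|))$, we get $L\in\mathsf{DTIME}^A(t_k)$ for some $k$.

Conversely, $\mathsf{ZPTIME}^A(n)$ and $\mathsf{DTIME}^A(t_k)$ are both contained in $\mathsf{BPTIME}^A(t_k)\subseteq\mathsf{BQTIME}^A(t_k)$. ∎

## 5. Optimality

### Proof of Theorem 2

If $t$ is tame, Theorem 1 gives an oracle relative to which the two classes coincide.

Suppose that $t$ is not tame. We follow [15]. For some $k$, we have $t_k(N)>2^N$ for infinitely many $N$. Put $u=t_{k+1}$. For $n=\lceil\sqrt N\rceil$ we have $t(n)\geq N$. Hence
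$$u(n)>2^{(n-1)^2}\quad\text{for infinitely many }n.\tag{2}$$

Assume $\mathsf{BPTIME}^A(t)=\mathsf{BPTIME}^A(n)$. Padding inputs of length $n$ to length $t_i(n)$ gives
$$\mathsf{BPTIME}^A(t_{i+1})\subseteq\mathsf{BPTIME}^A(t_i)$$
for every $i$. Thus $\mathsf{DTIME}^A(u)\subseteq\mathsf{BPTIME}^A(n)$.

Now consider the following deterministic algorithm. On an input $1^e0y$ of length $n$, spend $u(n)$ steps trying to compute, by exhaustive search, the acceptance probability of the $e$-th linearly clocked probabilistic oracle machine on this input. Accept exactly when the search finishes and the probability is below $1/2$.

For fixed $e$ the search takes $2^{O(n)}$ steps, so by (2) it finishes on some such input. The resulting language lies in $\mathsf{DTIME}^A(u)\setminus\mathsf{BPTIME}^A(n)$, a contradiction. ∎

### The number of coins

Our simulation uses $O(n)$ coins. No oracle allows the exponent to be lowered. In particular, the following holds without an oracle.

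**Proposition 7.** *For every oracle $A$, integer $k\ge1$ and $0<\varepsilon<1$, some language in $\mathsf{BPP}^A$ has no bounded-error $A$-oracle algorithm using time $O(n^k)$ and $O(n^{1-\varepsilon})$ coins.*

*Proof.* Suppose otherwise. We first show $\mathsf{NP}^A\subseteq\mathsf{BPP}^A$. Let $M_1,M_2,\dots$ list the probabilistic oracle machines.

Define a language $U$ whose inputs are tuples $(e,\varphi,y,r_1,\dots,r_i)$, padded to some length $N$. Here $\varphi$ is an oracle circuit, $y$ assigns all but its last $i$ inputs, and each $r_a$ is a list of coin sequences. Malformed inputs are rejected.

- If $i=0$, the answer is $\varphi^A(y)$.
- If $i>0$, form the two tuples $(e,\varphi,yc,r_1,\dots,r_{i-1})$ for $c\in\{0,1\}$, padded to the same length $N$. Run $M_e^A$ on each tuple with every coin sequence in $r_i$. A run rejects if it exceeds $N^{k+1}$ steps or exhausts its coins. Take the majority answer for each $c$, and output the OR of the two majorities.

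Clearly $U\in\mathsf P^A$. By assumption, some $M_e^A$ decides $U$ in time $O(N^k)$ with $O(N^{1-\varepsilon})$ coins. Fix this $e$.

Let $\varphi$ have description length $z$ and $d\le z$ inputs. Put $N=z^{\lceil3/\varepsilon\rceil}$. Choose independent random lists $r_1,\dots,r_d$, each containing $O(z)$ coin sequences, enough for a majority vote to err with probability at most $2^{-2z}$. Their total length is $O(z^2N^{1-\varepsilon})=o(N)$, so all tuples fit when $z$ is large.

The list $r_i$ is independent of the tuples on which it is used. There are fewer than $2^{z+1}$ relevant tuples in all. So with probability at least $1-2^{1-z}$, every majority equals the correct value of $U$. In that event, induction on $i$ shows that $U(e,\varphi,y,r_1,\dots,r_i)=1$ exactly when $y$ extends to a satisfying assignment of $\varphi^A$. Taking $i=d$ decides satisfiability. Thus $\mathsf{NP}^A\subseteq\mathsf{BPP}^A$.

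We finish with three standard relativizing results. First, $\mathsf{NP}^A\subseteq\mathsf{BPP}^A$ implies $\mathsf{PH}^A\subseteq\mathsf{BPP}^A$ [17, 23]. Second, $\mathsf{BPTIME}^A(n^k)$ has $A$-oracle circuits of size $O(n^c)$, where $c$ depends only on $k$ [4]. Third, for every $c$, some language in $\mathsf{PH}^A$ has no such circuits [14]. Together these contradict our assumption. ∎

## 6. Certifying bounded error

The class $\mathsf{BPP}_T$ of [2] consists of the languages of polynomial-time algorithms whose error bound is provable in a theory $T$.

More generally, call a set of polynomially clocked probabilistic oracle machines a *certification scheme for $A$* if it is recursively enumerable in $A$ and each member has bounded error on all inputs with oracle $A$. Every sound recursively axiomatized theory with a predicate for $A$ gives such a scheme.

**Corollary 8.**

1. *There is an oracle $A$ for which some certification scheme captures all of $\mathsf{BPP}^A$, but no scheme does so with a fixed polynomial overhead. Precisely, for every scheme and every $c$, some language in $\mathsf{ZPTIME}^A(n)$ has no certified machine with clock $O(n^c)$.*
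2. *There is an oracle $A$ for which every certification scheme misses some language in $\mathsf{ZPTIME}^A(n)$ altogether.*

*Proof.* For part 1, use Theorem 1 with $t(n)=n^2$. The clocked deterministic machines capture $\mathsf{BPP}^A=\mathsf P^A$. Given an integer $c\geq1$, put $u(n)=n^{c+1}$. For part 2, use Theorem 1 with $t(n)=n^{2+\lceil\log n\rceil}$, and put $u=t$.

Given a scheme, define a language as follows. On input $x=1^e0y$, run the enumeration for $|x|$ steps. If machine $e$ has appeared and its clock on $x$ is at most $u(|x|)$, simulate it on $x$ and negate the answer. Otherwise reject.

This algorithm has bounded error and runs in time $u^{O(1)}$. By Theorem 1, its language is in $\mathsf{ZPTIME}^A(n)$. It differs from the language of every certified machine whose clock is eventually at most $u$. ∎

Oracles relative to which $\mathsf{BPP}$ has no effective presentation go back to [12]. Theorem 1 and part 1 show that even a positive answer to the enumeration question of [2] would not yield a time hierarchy by relativizing methods.

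## 7. What remains open

The unrelativized question $\mathsf{BPTIME}(n)\neq\mathsf{BPP}$ is not decided here. Theorem 1 shows that any proof of it must be nonrelativizing. Our argument needs stability on both yes- and no-instances, so it does not cover $\mathsf{MA}$ or $\mathsf{AM}$ themselves. It also gives no algebrization barrier, since changing one oracle bit changes most values of a low-degree extension.
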